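# The spectrum of the Dirichlet $p$-Laplacian can be uncountable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<2$ we construct smooth, strictly convex planar domains, arbitrarily close to the disc, on which the Dirichlet spectrum of the $p$-Laplacian contains a Cantor set. This gives a negative answer to the long-standing question of whether this spectrum is always discrete, or at least countable.

## 1. Introduction

The spectrum of the $p$-Laplacian in a bounded domain $\Omega$ is the set of $\lambda$ for which
$$-\Delta_pu=\lambda|u|^{p-2}u$$
has a nonzero weak solution $u\in W_0^{1,p}(\Omega)$. Minimax methods produce divergent sequences of eigenvalues. The Weyl laws of Mazurowski [Ma] and Bobkov [B1], and the Pleijel-type bounds of [B1], concern such sequences. The underlying question, which goes back to [FNSS], is whether the whole spectrum can be enumerated at all.

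**Previous results.** The spectrum is discrete for $p=2$ and in dimension one. The first eigenvalue is always simple and isolated [An, Lin]. On finite graphs the spectrum is finite [Co]. The strongest results in the opposite direction are the following.

- Binding and Rynne [BR] obtained any finite number of non-minimax eigenvalues for periodic and Neumann problems with a weight or potential.
- Brasco and Franzina [BF] found a non-discrete spectrum for a different problem, with an $L^q$ constraint, $q<p$, on disconnected sets.
- Bobkov [B2] found an eigenvalue of the present problem outside the Ljusternik–Schnirelman sequence, in certain rectangles with $p>2$ close to $2$.

As stated in [B2], neither discreteness nor countability of the spectrum was known. We show that both fail.

Let $D\subset\mathbb R^2=\mathbb C$ be the unit disc and $D^+=D\cap\{x_2>0\}$. Let $\lambda_*$ be the first eigenvalue of $D^+$, denoted $\lambda_\ominus(p)$ in [B1]. For a small function $V$ on $\mathbb T=\mathbb R/\pi\mathbb Z$, put
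$$\Omega_V=\{re^{i\theta}:0\le r<1+V(\theta)\}.$$

**Theorem.** *Let $1<p<2$, $j\in\mathbb N$ and $\varepsilon>0$. There are $V\in C^\infty(\mathbb T)$ with $\|V\|_{C^j}<\varepsilon$, and positive numbers $\delta_n$ with $\delta_0<\varepsilon$ and $\delta_{n+1}<\delta_n/3$, such that for every choice of signs*
$$\lambda_*+\sum_{n=0}^\infty\pm\,\delta_n$$
*is a Dirichlet eigenvalue of the $p$-Laplacian in $\Omega_V$. Each of these eigenvalues has an eigenfunction with exactly two nodal domains.*

In particular, no countable family of minimax constructions exhausts the spectrum of these domains, and no Weyl law holds for their full spectrum. We make no claim for $p>2$, for higher dimensions, or for the disc itself.

**Outline.** As in [BR], we break up a circle of eigenfunctions. Sections 2–4 construct a smooth function $g_V$ of the rotation angle whose critical values are eigenvalues of $\Omega_V$. Section 5 shows that its shape derivative has a kernel that is singular where the nodal line meets the boundary. Section 6 uses this singularity to split a very flat critical point of $g_V$ into two flatter ones, and then iterates.

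**Tools.** We use freely the Harnack inequality [Tr], the Hopf lemma [Va], $C^{1,\gamma}$ estimates up to the boundary [Lie], and linear elliptic theory [GT]. We also use the following results.

- **(A)** The first eigenfunction of a bounded convex domain is log-concave ([Sa]; nonsmooth domains follow by approximation).
- **(B)** Two positive $p$-harmonic functions in a quadrant that vanish continuously on its boundary are proportional. This follows by applying the Hölder estimate for ratios in [LN] on balls of radius tending to infinity.
- **(C)** A smooth convex solution of an elliptic equation $a^{ij}(\nabla w)w_{ij}=1$ in a connected open set has Hessian of constant rank [KL].
- **(D)** Let $\phi$ be a convex Alexandrov solution of $\det D^2\phi=c|\xi|^b$ near $0\in\mathbb R^2$, with $c>0$, $-2<b<0$, $\phi(0)=0$ and $\nabla\phi(0)=0$. Then the ratio of $\phi$ to the homogeneous radial solution tends to $1$ at $0$ [DS, Theorem 1.5].
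- **(E)** If $\Delta_pw$ is bounded, then $|\nabla w|^{p-2}\nabla w\in W^{1,2}_{\rm loc}$ [CM].

Throughout, $1<p<2$, $p'=p/(p-1)$, and
$$A(\xi)=|\xi|^{p-2}\big(I+(p-2)|\xi|^{-2}\xi\otimes\xi\big).$$
"Odd" without qualification means $v(-x)=-v(x)$.

## 2. The eigenfunction in the disc

Let $u$ be the positive first eigenfunction of $D^+$, normalized so that its maximum $M$ satisfies $\lambda_*M^{p-1}=1$. Extend it oddly in $x_2$. It is then an eigenfunction of $D$, even in $x_1$. Put $e=(1,0)$ and $u_\theta=x_1\partial_2u-x_2\partial_1u$.

By (A), the critical points of $u$ in $D^+$ are its maximum points. They form a symmetric convex set $\mathcal C$, which has empty interior because $\Delta_pu\ne0$. Fix $m\in\mathcal C$ on the $x_2$-axis. In the quarter disc $Q=D^+\cap\{x_1>0\}$, (A) and symmetry give $\partial_1u\le0$. The strong maximum principle gives $\partial_1u<0$ in $Q\setminus\mathcal C$.

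**Lemma 1.** *Let $G_1,G_2$ be discs or half-discs with first eigenvalue $\lambda_*$. Let $u_1,u_2$ be positive first eigenfunctions, extended by zero, with $u_2>u_1$ somewhere. Then no component $\omega$ of $\{u_1>u_2\}$ is contained in $G_2$.*

*Proof.* Otherwise $\phi=(u_1-u_2)1_\omega$ belongs to $W_0^{1,p}(G_1\cap G_2)$. For $J(v)=\int(|\nabla v|^p-\lambda_*|v|^p)$ we have
$$J(u_1-\phi)+J(u_2+\phi)=J(u_1)+J(u_2)=0.$$
Both terms on the left are nonnegative. By simplicity, $\phi$ is a positive multiple of $u_2$. This is impossible where $u_2>u_1$. ∎

Apply the lemma to $u^+$ and its reflection across the line $\theta=\theta_0\in(0,\pi/2)$. It gives $u(re^{i\theta})\le u(re^{i(2\theta_0-\theta)})$ for $0<\theta<\theta_0$. Hence $u_\theta\ge0$ in the right half-disc.

### The model at the boundary

We use the classical hodograph method; see [IM]. Write $\xi=\varrho e^{i\vartheta}$. The equation $\operatorname{div}(\operatorname{cof}A(\xi)\nabla f)=0$ reads
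$$f_{\varrho\varrho}+(p-1)(\varrho^{-1}f_\varrho+\varrho^{-2}f_{\vartheta\vartheta})=0.\tag{1}$$
For $l>0$, its separated solutions of locally finite energy are $\varrho^{k_l}e^{\pm il\vartheta}$, where
$$k_l=\tfrac{2-p}2+\sqrt{\big(\tfrac{2-p}2\big)^2+(p-1)l^2}.$$
The function $l\mapsto k_l$ is increasing and strictly convex, and $k_1=1$. Thus
$$k_2<2k_2-1<k_3.\tag{2}$$

For $f=\varrho^{k_2}\sin2\vartheta$, the gradient
$$\nabla f=\varrho^{k_2-1}e^{i\vartheta}(k_2\sin2\vartheta+2i\cos2\vartheta)$$
is nonzero and has winding number $-1$. By homogeneity $D^2f\neq0$, so (1) gives $\det D^2f<0$. Therefore $\nabla f$ is a diffeomorphism of the punctured plane.

The Legendre transform of $f$, which equals $(k_2-1)f(\xi)$ at $x=\nabla f(\xi)$, is thus $p$-harmonic. It is odd in each coordinate, vanishes only on the axes, and is homogeneous of degree
$$\alpha=k_2/(k_2-1).$$
Let $U_e$ be its multiple that is positive in $\{x_1<0<x_2\}$ and has maximum $1$ on $\overline D$. Put
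$$\Pi_e=\{x_1<0\},\quad\kappa_e=\alpha,\qquad\Pi_m=\mathbb R^2,\quad\kappa_m=p',\quad U_m=-|x|^{p'}.$$

Let $S=\{\pm m,\pm e\}$. When $z\in\{m,e\}$ is understood, write
$$D_r=D\cap B_r(z),\qquad N(r)=\sup_{D_r}|u-u(z)|.$$

**Proposition 2.** *We have $\nabla u\ne0$ in $\overline D\setminus S$. For $z\in\{m,e\}$, as $r\to0$,*
$$\frac{u(z+rx)-u(z)}{N(r)}\longrightarrow U_z(x)$$
*in $C^1_{\rm loc}(\overline{\Pi}_z)$, and in $C^{2,\eta}_{\rm loc}(\overline{\Pi}_z\setminus\{0\})$ for $\eta<p-1$. At $e$, convergence is understood after flattening the boundary.*

*Proof.* It suffices to prove $C^1$ convergence. Schauder estimates then give the stronger convergence. It also follows that $\mathcal C=\{m\}$ (compare [BMS]), and the Hopf lemma gives $\nabla u\neq0$ on $\partial D^+\setminus\{\pm e\}$.

**The point $e$.** Let $a_r=(1-3r,3r)$. From any point of $D^+\cap B_{2r}(e)$, move along a circle about $0$ up to height $3r$, then left to $a_r$. The function $u$ does not decrease along this path. By Harnack's inequality,
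$$N(2r)\le u(a_r)\le Cu(a_{r/5})\le CN(r).$$
So the rescalings are precompact in $C^1_{\rm loc}$. Every limit is $p$-harmonic in $\Pi_e$, zero on $\partial\Pi_e$, odd in $x_2$, and positive for $x_2>0$. By (B) and the normalization, it equals $U_e$.

**The point $m$.** Put
$$w_r(x)=r^{-p'}(M-u(m+rx)),\qquad\sigma^r=|\nabla w_r|^{p-2}\nabla w_r.$$
Then $w_r\ge0=w_r(0)$ and
$$\operatorname{div}\sigma^r=f_r:=(1-r^{p'}w_r/M)^{p-1}.$$
By Harnack's inequality, the $w_r$ are precompact in $C^1_{\rm loc}$. Let $\mathcal B$ be the set of their limits as $r\to0$. It is closed under limits and under the rescalings $w\mapsto s^{-p'}w(s\,\cdot)$. Each $w\in\mathcal B$ is even in $x_1$, is convex by (A), and solves $\Delta_pw=1$.

*Step 1: the zero set of $w\in\mathcal B$ lies in the $x_1$-axis.*

Otherwise, by symmetry and convexity, it contains a segment of the $x_2$-axis. Let $c_r$ and $y_r^\pm$ be the images of its midpoint and endpoints under $x\mapsto m+rx$. Along the sequence defining $w$, we have $u(y_r^\pm)=M-o(r^{p'})$.

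Let $B$ be the disc centered at $c_r$ with first eigenvalue $\lambda_*$. Normalize its first eigenfunction by $\tilde u(c_r)=M+\epsilon r^{p'}$. The radial equation gives $\tilde u(c_r)-\tilde u(x)\ge c|x-c_r|^{p'}$ near $c_r$. For small $\epsilon$, and then small $r$, we get $\tilde u>u$ at $c_r$ and $\tilde u<u$ at $y_r^\pm$.

By Lemma 1, the component $\omega$ of $\{\tilde u>u^+\}$ containing $c_r$ meets $B\setminus D^+$. Every point of $B\setminus D^+$ can be joined to the $x_2$-axis within $B\setminus D^+$, either horizontally or along a circle about $0$. Thus $\omega$ contains a point of this axis outside $D^+$.

Join that point to $c_r$ by a path in $\omega\cap\{x_1\ge0\}$. The path and its mirror image form a loop in $\omega\subset B$ that winds around one of $y_r^\pm$. The component of $\{u^+>\tilde u\}$ containing the latter point is then contained in $B$. This contradicts Lemma 1.

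*Step 2: the function $w_\flat=|x_2|^{p'}/p'$ is not in $\mathcal B$.*

For $x_1,x_2>0$, set
$$T^r(x)=\int_{-x_2}^{x_2}\sigma_1^r(x_1,y)\,dy>0,\qquad\Theta(r)=T^r(1,1).$$
Then $T^r(s,s)=s^2\Theta(sr)$. If $w_\flat\in\mathcal B$, we can fix a small $r_0$ and choose $r_j\to0$ with
$$\epsilon_j:=\Theta(r_j)=\min_{[r_j,r_0]}\Theta\longrightarrow0.$$
Any limit $w$ of $w_{r_j}$ has $\partial_1w\ge0$ for $x_1>0$, with equality on $\{1\}\times[-1,1]$. The strong maximum principle in each open quadrant gives $\partial_1w\equiv0$. Hence $w_{r_j}\to w_\flat$.

On compact subsets of $\{x_1>0,\ x_2\ne0\}$, the positive functions $q_j=\partial_1w_{r_j}/\epsilon_j$ satisfy
$$\operatorname{div}(A(\nabla w_{r_j})\nabla q_j)=o(1)q_j,$$
with smoothly convergent coefficients. The normalization and Harnack's inequality bound them locally. So a subsequence converges smoothly there to a function $q$.

Put $\bar q(x)=q(x_1,x_2)+q(x_1,-x_2)$ and $T_j=T^{r_j}/\epsilon_j$. Then $\partial_2T_j\to x_2^{2-p'}\bar q$ in $C^1_{\rm loc}$. The divergence theorem gives
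$$\partial_1T^r=\int_{-x_2}^{x_2}f_r\,dy-\sigma_2^r(x_1,x_2)+\sigma_2^r(x_1,-x_2).$$
Since $p<2$, we have $|\partial_1f_r|\le Cr^{p'}|\sigma_1^r|$ on bounded sets. Differentiating once more therefore gives
$$\partial_{11}T_j=o(1)T_j-(p-1)x_2^{2-p'}\partial_2\bar q+o(1).$$
As $T_j\ge0$ and $T_j(1,1)=1$, these relations bound $T_j$ locally. A subsequence converges in $C^2_{\rm loc}$ to a nonnegative solution of
$$T_{11}+(p-1)T_{22}+(2-p)x_2^{-1}T_2=0\tag{3}$$
in the open quadrant. By the choice of $r_j$, we have $T(1,1)=1$ and $T(s,s)\ge s^2$ for $s\ge1$.

Choose $\gamma<1$ close to $1$ and then $\delta>0$ with
$$\delta^2<\gamma\big((p-1)(\gamma-1)+2-p\big).$$
Then $x_2^\gamma\sin x_1$ is a subsolution of (3) in $(0,\pi)\times(0,\delta)$. For any nonnegative solution $\tilde T$ in the quadrant, Harnack's inequality and the Hopf barrier give $\tilde T(x_1,\delta)\ge c\,\tilde T(1,1)\sin x_1$ on $(0,\pi)$. By comparison,
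$$\tilde T(t,t)\ge c\,t^{1+\gamma}\tilde T(1,1)\qquad\text{for small }t,$$
with $c$ independent of $\tilde T$. Taking $\tilde T=T(s\,\cdot)$ and $t=1/s$ gives $1\ge cs^{1-\gamma}$ for all large $s$, a contradiction.

*Step 3: the function $w_\circ=2^{1-p'}|x|^{p'}/p'$ is in $\mathcal B$.*

Let $w\in\mathcal B$. If $w$ vanished on a horizontal segment, a blow-up of $w$ at $0$ would vanish on the whole $x_1$-axis. By convexity it would equal $w_\flat$. So $w$ vanishes only at $0$, and the image of $\nabla w$ contains a neighborhood of $0$. By Sard's theorem and (C), $D^2w>0$ away from $0$.

The Legendre transform $w^*$ is therefore $C^1$ near $0$ and smooth away from $0$. Put $\phi=w^*-|\xi|^p/p$. The eigenvalues $\mu_1,\mu_2$ of $A(\nabla w)D^2w$ are positive and have sum $1$. Hence $A^{-1}D^2\phi$ has eigenvalues $\mu_2/\mu_1$ and $\mu_1/\mu_2$. Thus $\phi$ is convex and
$$\det D^2\phi=\det A(\xi)=(p-1)|\xi|^{2p-4}.$$
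There is no Monge–Ampère mass at $0$ because $\phi\in C^1$. By (D), $\phi\sim|\xi|^p/p$, so $w^*\sim2|\xi|^p/p$. The blow-up of $w$ at $0$ is therefore $w_\circ$.

*Step 4: $w_r\to w_\circ$.*

Put $Z^r=\sigma^r-x/2$ and $\epsilon(r)=r+\sup_{B_1}|Z^r|$. By Step 3, $\liminf_{r\to0}\epsilon(r)=0$. It suffices to find $s\in(0,1)$ such that $\epsilon(sr)\le\epsilon(r)/2$ whenever $\epsilon(r)$ is small enough.

By (E), $Z^r\in W^{1,2}_{\rm loc}$. Almost everywhere, $DZ^rA(\nabla w_r)$ is symmetric and $\operatorname{tr}DZ^r=O(r^{p'})$. Consequently
$$|DZ^r|^2\le-C\det DZ^r+Cr^{2p'}.$$
Suppose $\epsilon(r_j)\to0$. Morrey's estimates for such maps [GT, §12.1] give a subsequence of $Z^{r_j}/\epsilon(r_j)$ that converges locally uniformly and weakly in $W^{1,2}_{\rm loc}(B_1)$.

The limit $Z$ is divergence-free, $|Z|\le1$, $Z(0)=0$, and $DZ\,A(x)$ is symmetric. Thus $Z=\nabla^\perp\Psi$, where in polar coordinates
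$$(p-1)\Psi_{rr}+r^{-1}\Psi_r+r^{-2}\Psi_{\theta\theta}=0.$$
The exponents of the $l$-th Fourier mode solve $(p-1)\gamma(\gamma-1)+\gamma=l^2$. Since $\Psi\in C^1$ and $\nabla\Psi(0)=0$, only a constant and the positive roots with $l\ge2$ occur. These roots exceed $2$, because $2p<4$.

Hence $|Z(x)|\le C|x|^{1+\delta}$ in $B_{1/2}$, with $C,\delta>0$ depending only on $p$. It follows that $\limsup_j\epsilon(sr_j)/\epsilon(r_j)\le Cs^\delta+s$, which is less than $1/2$ for small $s$. ∎

## 3. The linearized equation

Let $d=\operatorname{dist}(\cdot,S)$. Proposition 2 gives, near $z$,
$$|\nabla u|\asymp N(d)/d,\qquad N(sr)/N(r)\to s^{\kappa_z}\quad(r\to0).$$
Its proof also gives $N(r)\asymp r^{p'}$ at $m$. Define
$$Lv=-\operatorname{div}(A(\nabla u)\nabla v)-(p-1)\lambda_*|u|^{p-2}v.$$
Let $\mu=|\nabla u|^{p-2}$, which is bounded below by a positive constant. Let $H$ be the Hilbert space of $v\in H_0^1(D)$ with $\|v\|_H^2=\int\mu|\nabla v|^2<\infty$.

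Put $\mu_r=(N(r)/r)^{p-2}$. Then $\mu\ge c\mu_r$ in $D_r$, and $\mu\asymp\mu_r$ in $D_r\setminus D_{r/2}$. We record two consequences.

*Density.* Functions in $C_c^\infty(D)$ that are constant near $\pm m$ are dense in $H$. To see this, cut off near $\pm e$, interpolate to an annular mean near $\pm m$, and use Poincaré's inequality on the annuli. Likewise, a function of $H$ supported in the upper or right half-disc can be approximated by such functions with compact support in that half-disc.

*Compactness.* The embedding $H\subset L^2(|u|^{p-2}dx)$ is compact. Away from $\pm e$ the zeros of $u$ are simple, so $|u|^{p-2}\in L^q$ for some $q>1$. On each annulus $D_r\setminus D_{r/2}$ about $e$, rescaling and Sobolev's inequality give
$$\int|u|^{p-2}v^2\le Cr^p\int\mu|\nabla v|^2.$$

Thus $L:H\to H^*$ is symmetric and satisfies the Fredholm alternative.

**Lemma 3.** *The odd part of the kernel of $L$ is spanned by $u$ and $u_\theta$.*

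*Proof.* Both functions lie in $H$ by Proposition 2, and both solve $Lv=0$ away from $S$. Their fluxes $A(\nabla u)\nabla v$ are bounded near $\pm m$. By density they lie in the kernel. The same argument shows that $L\partial_iu=0$ near $m$.

An odd kernel element is the sum of two kernel elements, one odd in $x_2$ and one odd in $x_1$. For the first, take $G=D^+$ and $\zeta=u$. For the second, take the right half-disc $G$ and $\zeta=u_\theta$, which is positive there by the strong maximum principle. For the dense class of test functions in $G$,
$$\langle L\varphi,\varphi\rangle=\int_G\zeta^2A(\nabla u)\nabla(\varphi/\zeta)\cdot\nabla(\varphi/\zeta).$$
Let $\varphi\to v1_G$, where $v$ is the kernel element in question. The left side tends to $0$. By Fatou's lemma, $v/\zeta$ is constant. ∎

### Expansions at the singular points

Let $L_z=-\operatorname{div}(A(\nabla U_z)\nabla\,\cdot)$. We describe its finite-energy solutions near $0$.

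At $m$, the separated solutions $r^\gamma e^{il\theta}$ satisfy
$$(p-1)\gamma(\gamma+2-p')=l^2.$$
Finite energy excludes the negative roots. Testing with a function that is constant near $0$ excludes $r^{p'-2}$. The modes $l=0,1$ therefore give the functions $1,\partial_1U_m,\partial_2U_m$. The next exponent, denoted $\kappa_m^+$, exceeds $p'$ because $2p<4$.

At $e$, change variables to $\xi=\nabla U_e(x)$, which maps $\Pi_e$ onto $\{0<\vartheta<\pi\}$. For $B=D^2U_e$, the identity $\operatorname{tr}(AB)=0$ and the Cayley–Hamilton theorem give $BAB=|\det B|\operatorname{cof}A$. Thus $L_ev=0$ becomes (1). Solutions that vanish on the boundary are sums of the modes $\varrho^{k_l}\sin l\vartheta$, $l\in\mathbb N$. The first two are multiples of $\partial_2U_e$ and $U_e$. By (2), the next has degree
$$\kappa_e^+=k_3/(k_2-1)>\alpha+1$$
in $x$.

Fix $\eta\in(0,p-1)$ with
$$p'+\eta<\kappa_m^+,\qquad\alpha+1+\eta<\kappa_e^+.$$
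Write $v=O_j(\omega(r))$ at $z$ if $v(z+r\,\cdot)$ has $C^{j,\eta}$ norm $O(\omega(r))$ on the rescaled annulus $D_r\setminus D_{r/2}$. Say that $F$ has *order $\gamma$* at $z$ if
$$F=\operatorname{div}(|\nabla u|^{p-1}G)+d^{-1}|\nabla u|^{p-1}h\tag{4}$$
near $z$, with $G=O_0(r^\gamma)$ and $|h|\le Cd^\gamma$. Denote the corresponding bound by $[F]$. Put
$$\mathcal Z_m=\operatorname{span}(u,\partial_1u,\partial_2u),\qquad\mathcal Z_e=\operatorname{span}(u,u_\theta).$$

**Lemma 4.** *Let $0<\gamma<\kappa_z^+-\kappa_z$. Suppose that, near $z$, the function $v$ has finite energy, vanishes on $\partial D$, and weakly solves $Lv=F$ with $F$ of order $\gamma$. Then*
$$v=\zeta+O_1(r^\gamma N(r))$$
*for a unique $\zeta\in\mathcal Z_z$. Both $\zeta$ and the remainder are bounded linearly by $[F]$ and the local $L^2$ norm of $v$. The same statement holds for $L_e$ on $\Pi_e$, with $U_e,\partial_2U_e$ in place of $u,u_\theta$.*

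*Proof.* Let $\|v\|_r$ be the root mean square of $v$ over $D_r$, and let $E(r)=\min_{\zeta\in\mathcal Z_z}\|v-\zeta\|_r$. For $\varphi\in H$ supported in $\overline{D_r}$, the Cauchy–Schwarz and Poincaré inequalities give
$$|\langle F,\varphi\rangle|\le C\mu_r^{1/2}r^\gamma N(r)[F]\,\|\varphi\|_H.$$
Also $\int|u|^{p-2}\varphi^2\le o(1)\|\varphi\|_H^2$ as $r\to0$. Testing with $v$ times a squared cutoff therefore yields
$$\mu_r^{-1}\int_{D_{r/2}}\mu|\nabla v|^2\le C\big(\|v\|_r+r^\gamma N(r)[F]\big)^2.\tag{5}$$

Fix $\kappa'\in(\kappa_z+\gamma,\kappa_z^+)$. We claim that there are $s\in(0,1/4)$ and $C_1$ such that, for all small $r$,
$$E(sr)\le s^{\kappa'}E(r)+C_1r^\gamma N(r)[F].\tag{6}$$
Suppose this fails for a given $s$. After subtracting elements of $\mathcal Z_z$ and normalizing, we obtain $r_j\to0$ and solutions $v_j$ with
$$\|v_j\|_{r_j}=1,\qquad r_j^\gamma N(r_j)[F_j]\to0,\qquad E_j(sr_j)>s^{\kappa'}.$$
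By (5), a subsequence of the rescaled functions converges strongly in $L^2$ on $\Pi_z\cap B_{1/2}$. The limit is a finite-energy weak solution of $L_zv=0$.

By the Fourier expansions above, the limit is within $C_0s^{\kappa_z^+}$ on $B_s$ of a combination of the listed low modes, where $C_0$ depends only on $p$. Each such combination is a limit of rescaled elements of $\mathcal Z_z$, by Proposition 2. This is a contradiction once $C_0s^{\kappa_z^+}<s^{\kappa'}$, and (6) follows.

Iterating (6) gives $E(r)\le Cr^\gamma N(r)$. The listed basis elements $\zeta_i$ of $\mathcal Z_z$ have sizes $n_i(r)$ equal to $1,N/r,N/r$ at $m$, and $N,N/r$ at $e$. Their normalized limits are linearly independent, so
$$\Big\|\sum c_i\zeta_i\Big\|_r\asymp\sum|c_i|\,n_i(r).$$
The $i$-th coefficients of the minimizers at scales $r$ and $sr$ thus differ by $O(r^\gamma N(r)/n_i(r))$. These errors decrease geometrically. Summing them gives $\zeta$ with $\|v-\zeta\|_r\le Cr^\gamma N(r)$. The displayed equivalence also gives uniqueness.

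Finally, apply the $C^{1,\eta}$ estimates of [GT, §8.11] on the rescaled annuli. They apply near the simple zeros of $u$, because with $Y=\nabla u/|\nabla u|^2$ we have
$$(p-1)|u|^{p-2}v=\operatorname{div}(|u|^{p-2}u\,vY)-|u|^{p-2}u\operatorname{div}(vY),$$
and $|u|^{p-2}u\in C^{0,p-1}$. The proof for $L_e$ is identical, without the potential term. ∎

## 4. Reduction to a smooth function of one variable

The nonlinearity is not a smooth function of the eigenfunction. We therefore take as the main unknown a diffeomorphism that transports $u$.

For $V\in C^2(\mathbb T)$ and $x=|x|e^{i\theta}$, put
$$\Phi_V(x)=x\Big(1+\chi_0(|x|)\big[V(\theta)-iV'(0)\log|x|\big]\Big).$$
Here $\chi_0$ is a smooth cutoff equal to $1$ near $1$ and to $0$ on $[0,(1+|m|)/2]$. The map $\Phi_V$ is odd, sends $\partial D$ to $\partial\Omega_V$, and has conformal differential at $\pm e$.

Let $\mathcal X$ be the Banach space of odd $X\in C^{1,\eta}(\overline D;\mathbb R^2)$ such that
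$$X|_{\partial D}=0,\qquad DX(e)=0,\qquad DX(m)=\ell(X)I\ \text{ for some }\ell(X)\in\mathbb R.$$
Fix a smooth even cutoff $\chi$, equal to $1$ near $\pm e$ and to $0$ near $\pm m$. For small $V$, $X\in\mathcal X$ and $a\in\mathbb R$, set
$$\Phi=\Phi_V+X,\quad u_a=(1+a\chi)u,\quad U=u_a\circ\Phi^{-1},\quad\lambda=\lambda_*(1+\ell(X))^{-p}.$$
The function $U$ is defined on $\overline{\Omega}_V$, vanishes on the boundary, and has exactly two nodal domains. The pullback of $-\Delta_pU-\lambda|U|^{p-2}U$ is
$$\mathcal F(V,X,a)=-\operatorname{div}\mathbf a(D\Phi,\nabla u_a)-\lambda\det D\Phi\,|u_a|^{p-2}u_a,$$
where $\mathbf a(B,\xi)=\det B\,|B^{-T}\xi|^{p-2}B^{-1}B^{-T}\xi$.

Fix an odd $\psi\in C_c^\infty(D\setminus S)$ with $\chi\psi=0$, $\int\psi u=0$ and $\int\psi u_\theta=1$.

**Proposition 5.** *Near $0\in C^2(\mathbb T)$ there is a $C^\infty$ map $V\mapsto(X,a,\tau)\in\mathcal X\times\mathbb R^2$, vanishing at $0$, such that $\mathcal F(V,X,a)=\tau\psi$.*

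*Proof.* Let $C_S^\eta$ be the space of $C^\eta(\overline D)$ functions vanishing on $S$. Let $\mathcal Y\subset H^*$ be the Banach space of odd distributions of the form (4), with $G\in C_S^\eta$ and $d^{-\eta}h\in L^\infty$. Give it the quotient norm.

*The map $\mathcal F$ is smooth with values in $\mathcal Y$.* Put $n=\nabla u/|\nabla u|$. For $z\in S$, the matrix $D\Phi(z)$ is a rotation times a number $s_z>0$. Let
$$c_z=s_z^{2-p}(1+a\chi(z))^{p-1},\qquad c=c_e\chi+c_m(1-\chi).$$
Subtracting $c$ times the equation for $u$ gives
$$\begin{aligned}\mathcal F={}&-\operatorname{div}\Big(|\nabla u|^{p-1}\big[\mathbf a(D\Phi,\nabla u_a/|\nabla u|)-cn\big]\Big)-|\nabla u|^{p-1}n\cdot\nabla c\\&+\big[c\lambda_*-\lambda(1+a\chi)^{p-1}\det D\Phi\big]|u|^{p-2}u.\end{aligned}$$

Near $z$, the first bracket is a constant multiple of $\mathbf a(D\Phi,n)-\mathbf a(D\Phi(z),n)$. This is the product of $D\Phi-D\Phi(z)$ and a smooth function of $(D\Phi,D\Phi(z),n)$. These arguments lie in the Banach algebra of functions that are $C^\eta$ away from $S$ and $O_0(1)$ at $S$. Composition with a smooth function is a smooth operation on this algebra, and its elements are bounded multipliers of $C_S^\eta$. So the first bracket is a smooth $C_S^\eta$-valued function of $(V,X,a)$.

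The middle term is supported away from $S$. The last bracket is a smooth $C^\eta$-valued function of $(V,X,a)$. It vanishes at $\pm m$, near which $d^{-1}|\nabla u|^{p-1}\asymp1$. Near $\pm e$ we have $|u|\le Cd|\nabla u|$. This proves smoothness.

*The derivative has a bounded right inverse.* The derivative of $\mathcal F-\tau\psi$ in $(X,a,\tau)$ at the origin is
$$L(a\chi u-X\cdot\nabla u)+p\lambda_*\ell(X)|u|^{p-2}u-\tau\psi.\tag{7}$$
This follows from the chain rule away from $S$. It holds in $H^*$ because $X\cdot\nabla u\in H$ has bounded flux near $\pm m$.

Let $F\in\mathcal Y$. The pairings of (7) with $u$ and $u_\theta$ are $p\lambda_*\ell(X)\int|u|^p$ and $-\tau$. After subtracting multiples of two fixed elements of the range, we may therefore assume that $F$ annihilates $u$ and $u_\theta$. By Lemma 3, there is an odd $v\in H$ with $Lv=F$.

Apply Lemma 4 with $\gamma=\eta$. Subtract a multiple of $u$ so that $v(m)=0$. Then subtract a multiple of $u_\theta$ to remove the $u_\theta$-term at $e$; this preserves $v(m)=0$. We obtain
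$$v=a\chi u-X_1\cdot\nabla u+v',$$
where $X_1\in\mathcal X$ is constant near each of $\pm m$ and zero near $\partial D$. The remainder $v'$ is $C^{1,\eta}$ away from $S$ and is $O_1(r^\eta N(r))$ at $S$.

The field $X_2=-v'\nabla u/|\nabla u|^2$ is $O_1(r^{1+\eta})$ at $S$. So $X_2\in\mathcal X$ and $\ell(X_2)=0$. The triple $(X_1+X_2,a,0)$ is mapped to $F$ by (7). All these choices are linear and bounded. The implicit function theorem completes the proof. ∎

Write $\Lambda(V)$ and $\tau(V)$ for the resulting values of $\lambda$ and $\tau$. If $\tau(V)=0$, then $\Lambda(V)$ is an eigenvalue of $\Omega_V$.

### The shape derivative

In $\Omega_V$ we have
$$-\Delta_pU-\Lambda|U|^{p-2}U=\tau\tilde\psi,\qquad\tilde\psi=(\psi/\det D\Phi)\circ\Phi^{-1}.$$
The tensor
$$\mathsf T=(|\nabla U|^p-\Lambda|U|^p)I-p|\nabla U|^{p-2}\nabla U\otimes\nabla U$$
is continuous on $\overline{\Omega}_V$. Away from $\Phi(S)$ the function $U$ is $C^2$, and $\operatorname{div}\mathsf T=p\tau\tilde\psi\nabla U$. Hence, for every $C^1$ vector field $Y$,
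$$\int_{\Omega_V}\mathsf T:DY=-(p-1)\int_{\partial\Omega_V}|\nabla U|^p\,Y\cdot\nu-p\tau\int_{\Omega_V}\tilde\psi\,Y\cdot\nabla U,\tag{8}$$
where $\nu$ is the outer normal.

Since $\int\psi u_a=0$, testing with $U$ gives $\int(|\nabla U|^p-\Lambda|U|^p)=0$. Pull this identity back to $D$ and differentiate with respect to $V$ in a direction $W$. The variation of $a$ contributes nothing, since $\chi\psi=0$. The variation of $\Phi$ contributes (8) with $Y=\dot\Phi\circ\Phi^{-1}$, for which $Y\cdot\nu\,ds=(1+V)W\,d\theta$. Therefore
$$D\Lambda(V)W=\int_{\mathbb T}K_VW\,d\theta+\tau(V)R(V)W.\tag{9}$$
Here $V\mapsto R(V)\in C^2(\mathbb T)^*$ is smooth, and
$$K_V(\theta)=-\frac{2(p-1)}{\|U\|_p^p}(1+V(\theta))\,|\nabla U(\Phi(e^{i\theta}))|^p=b_V(\theta)\,|\nabla u(e^{i\theta})|^p.\tag{10}$$
On $\partial D$ we have $|\nabla U\circ\Phi|=(1+a\chi)|D\Phi^{-T}e^{i\theta}|\,|\nabla u|$. So $b_V<0$, and $V\mapsto b_V\in C^0(\mathbb T)$ is smooth.

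Now take the rotation field $Y=ix$ in (8). The left side vanishes, and $Y\cdot\nu\,ds=-(1+V)V'\,d\theta$. Combining this with (9) gives, for $V\in C^3$,
$$D\Lambda(V)V'=\tau(V)\Big[R(V)V'-\frac p{\|U\|_p^p}\int\tilde\psi\,U_\theta\Big].$$
The bracket is nonzero at $V=0$. Choose a small open ball $\mathcal U$ about $0$ in $C^3(\mathbb T)$ on which the bracket is nonzero and $\partial\Omega_V$ has positive curvature.

For smooth $V\in\mathcal U$, put
$$V_t=V(\cdot+t),\qquad g_V(t)=\Lambda(V_t).$$
Since $\Omega_{V_t}$ is a rotation of $\Omega_V$, we have proved the following.

**Corollary 6.** *The function $g_V$ is smooth, and $\tau(V_t)$ is a smooth nonvanishing multiple of $g_V'(t)$. Every critical value of $g_V$ is an eigenvalue of $\Omega_V$, with an eigenfunction that has exactly two nodal domains.*

## 5. The singularity of the kernel

**Lemma 7.** *There is $\beta=\beta(p)>0$, not an even integer, such that for every smooth $V\in\mathcal U$ the following hold uniformly in $t$.*

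*(a) The function $K_{V_t}$ is bounded in every $C^j$ on compact subsets of $\mathbb T\setminus\{0\}$.*

*(b) As $\theta\to0$,*
$$K_{V_t}(\theta)=P_t(\theta)+c(t)|\theta|^\beta+O(|\theta|^{\beta+\eta}),$$
*where $P_t$ is a polynomial of degree at most $\beta$, and $c$ is smooth and nowhere zero.*

*Proof.* Let $U$ and $\Phi$ correspond to $V_t$. The estimates below are uniform in $t$, because the maps $\Phi^{\pm1}$ are uniformly $C^{1,\eta}$ and the domains are congruent.

(a) Near a boundary point other than $\Phi(\pm e)$, the function $U$ solves the eigenvalue equation with nonzero gradient, and is $C^{2,\eta}$. In suitable Cartesian coordinates, write its level sets $|U|=y$ as graphs $x_2=h(x_1,y)$. Then $h$ solves an elliptic equation $a^{ij}(\nabla h)h_{ij}=\Lambda y^{p-1}$, with smooth data on $y=0$.

This equation is invariant under translations in $x_1$. Schauder estimates for difference quotients therefore bound every $\partial_1^jh$ in $C^{2,\eta}$. So $|\nabla U|=\sqrt{1+h_1^2}/|h_y|$ is smooth along the boundary, which proves (a).

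(b) *A first rate of convergence.* The holomorphic field $Y=(x^2-1)/2$ is tangent to $\partial D$. A direct calculation gives
$$L(Y\cdot\nabla u)=(2-p)|\nabla u|^{p-2}\partial_1u+p\lambda_*x_1|u|^{p-2}u,$$
which has order $1$ at $e$. Apply Lemma 4, and use Proposition 2 to identify the coefficients. This gives
$$Y\cdot\nabla u=\alpha u+O_1(r^\eta N(r)).$$

In the coordinate $2(x-1)/(x+1)\in\Pi_e$, the field $Y$ becomes $r\partial_r$. So, in this coordinate, $f(r)=r^{-\alpha}u(r\,\cdot)$ satisfies $\|rf'(r)\|\le Cr^\eta\|f(r)\|$ in $C^{1,\eta}$ of a fixed half-annulus. By Gronwall's inequality, $f(r)$ converges at rate $r^\eta$ to a nonzero limit. Therefore $u=cU_e+O_1(r^{\alpha+\eta})$ with $c>0$.

After a rigid motion taking $\Phi(e)$ to $0$, the domain $\Omega_{V_t}$ is locally
$$\{x_1<-\phi(x_2)\},\qquad\phi(y)=\tfrac12\varkappa y^2+O(y^3),$$
where $\varkappa=\varkappa(t)>0$ is the curvature. Since $\Phi\in C^{1,\eta}$ is conformal at $e$, a positive multiple $\tilde U$ of $U(x_1-\phi(x_2),x_2)$ satisfies
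$$v:=\tilde U-U_e=O_1(r^{\alpha+\eta})\quad\text{in }\Pi_e.$$

*The curvature term.* By (2), there is $l\in(2,3)$ with $k_l=2k_2-1$. In the hodograph variables, put
$$h=C\varrho^{k_l}\sin\big(l(\vartheta-\pi/2)\big).$$
This function solves $L_eh=0$, is odd in $x_2$, and is homogeneous of degree $\alpha+1$ in $x$. Since $\sin(l\pi/2)\ne0$, we can choose $C\ne0$ so that
$$U_1=h-\tfrac12x_2^2\,\partial_1U_e$$
vanishes on $\partial\Pi_e$.

On this line, symmetry gives $\partial_{11}U_e=0$ and $\partial_1\varrho=0$, and hence $\partial_1\vartheta\neq0$. Since also $\cos(l\pi/2)\neq0$, we obtain
$$\partial_1U_1(0,y)=c_*|y|\,\partial_1U_e(0,y),\qquad c_*\ne0.\tag{11}$$

Suppose that $v=O_1(r^{\alpha+\gamma})$ for some $0<\gamma\le1$. Expand the flattened equation about $U_e$ and the identity map. As in (7), the linear part is $L_e(v+\phi\,\partial_1U_e)$. The quadratic remainder has order $2\gamma$, the eigenvalue term has order $p$, and the cubic part of $\phi$ contributes order $2$. Hence $L_e(v-\varkappa U_1)$ has order $\min(2\gamma,p)$.

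Lemma 4 for $L_e$ now gives
$$v-\varkappa U_1=O_1\big(r^{\alpha+\min(2\gamma,\,1+\eta)}\big).$$
The low modes are absent because the left side is $o(r^\alpha)$. After finitely many repetitions,
$$\tilde U=U_e+\varkappa U_1+O_1(r^{\alpha+1+\eta}).$$

*Conclusion.* Put $\beta_0=p(\alpha-1)$. Along the boundary, $y=x_2$ is a smooth function of $(\theta,t)$ that vanishes at $\theta=0$ and has $\partial_\theta y>0$ there. By (10) and (11),
$$K_{V_t}(\theta)=c_0(t)|\theta|^{\beta_0}\big(1+c_1(t)\theta+c_2(t)|\theta|+O(|\theta|^{1+\eta})\big).$$
Here $c_0(t)$ is a fixed positive multiple of $b_{V_t}(0)$, and $c_2(t)=p\,c_*\varkappa(t)\,\partial_\theta y(0,t)$. Both are smooth and nowhere zero.

If $\beta_0$ is not an even integer, take $\beta=\beta_0$ and $P_t=0$. Otherwise the first two terms form a polynomial, and we take $\beta=\beta_0+1$. ∎

## 6. Construction of the Cantor set

Call $t_0$ a *$k$-flat point* for $V$ if $g_V^{(j)}(t_0)=0$ for $1\le j\le k$.

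**Lemma 8.** *Let $k>2\beta+6$ be an integer, let $V\in\mathcal U$ be smooth, and let $t_1,\dots,t_n\in\mathbb T$ be distinct $k$-flat points. For every sufficiently small $\rho>0$ there is $W\in C^\infty(\mathbb T)$ such that all the points $t_i\pm\rho$ are $(k+1)$-flat for $V+W$, and*
$$g_{V+W}(t_i\pm\rho)=g_V(t_i)\pm\rho^k.$$
*Moreover, $\|W\|_{C^{\lfloor k/2\rfloor}}\to0$ as $\rho\to0$.*

*Proof.* Let $\mathcal Pw=|\cdot|^\beta*w$, and let
$$\mathcal Jf=\big(f^{(j)}(\pm1)\big)_{0\le j\le k+1}\in\mathbb R^{2k+4}.$$
We first show that $\mathcal J\mathcal P$ maps $\{\phi^{(k)}:\phi\in C_c^\infty(\mathbb R)\}$ onto $\mathbb R^{2k+4}$. Otherwise some nonzero distribution $\mathfrak d$ supported on $\{\pm1\}$ satisfies $\partial^k(|\cdot|^\beta*\mathfrak d)=0$. Away from $0$, the Fourier transform of $|\cdot|^\beta$ is
$$-2\Gamma(\beta+1)\sin(\pi\beta/2)\,|\xi|^{-\beta-1}.$$
It has no zeros, because $\beta$ is not an even integer. So the entire function $\hat{\mathfrak d}$ vanishes identically, a contradiction.

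Choose a subspace $\mathcal E$ of these $k$-th derivatives on which $\mathcal J\mathcal P$ is an isomorphism. For $\mathbf w=(w_1,\dots,w_n)$ in a bounded subset of $\mathcal E^n$, let $W$ be the $\pi$-periodization of
$$\rho^{k-\beta-1}\sum_{i=1}^nw_i\big((\theta-t_i)/\rho\big).$$
Then $\|W\|_{C^j}=O(\rho^{k-\beta-1-j})$, which tends to zero for $j\le k/2$.

We claim that, uniformly in $\mathbf w$,
$$\rho^{-k}\big[g_{V+W}(t_i+\rho s)-g_V(t_i)\big]\longrightarrow c(t_i)\,\mathcal Pw_i(s)\quad\text{in }C^{k+1}([-2,2]).\tag{12}$$
Write $t=t_i+\rho s$. By Taylor's formula and (9), the bracket equals
$$\begin{aligned}&\big[g_V(t)-g_V(t_i)\big]+\tau(V_t)R(V_t)W_t\\&\quad+\int_0^1(1-\sigma)D^2\Lambda(V_t+\sigma W_t)[W_t,W_t]\,d\sigma+I(s),\end{aligned}$$
where $I(s)=\int_{\mathbb T}K_{V_t}(\theta)W(\theta+t)\,d\theta$.

The function $W_t$ and all its $s$-derivatives are $O(\rho^{k-\beta-3})$ in $C^2(\mathbb T)$. In the $C^{k+1}$ norm with respect to $s$, the first three terms are therefore bounded as follows.

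- The first is $O(\rho^{k+1})$, by flatness.
- The second is $O(\rho^k\rho^{k-\beta-3})$, by flatness and Corollary 6.
- The third is $O(\rho^{2k-2\beta-6})$, since $\Lambda$ is smooth near the compact set $\{V_t\}$.

All three are $o(\rho^k)$.

It remains to treat $I$. As $w_i$ is a $k$-th derivative, it annihilates polynomials of degree less than $k$. By Lemma 7(b), its contribution to $I(s)$ is
$$\rho^{k-\beta}\int K_{V_t}(\rho y)\,w_i(y+s)\,dy=\rho^kc(t_i)\,\mathcal Pw_i(s)+O(\rho^{k+\eta}).$$
Every other bump contributes $O(\rho^{2k-\beta})$, by Lemma 7(a) and $k$ integrations by parts. Thus $f=\rho^{-k}I-c(t_i)\mathcal Pw_i$ satisfies $\|f\|_{C^0}=O(\rho^\eta)$.

Since $t\mapsto K_{V_t}\in C^0(\mathbb T)$ is smooth, we also have $\|f\|_{C^J}=O(\rho^{-\beta})$ for every fixed $J$. For $J$ large, interpolation gives
$$\|f\|_{C^{k+1}}\le C_J\|f\|_{C^0}^{1-(k+1)/J}\|f\|_{C^J}^{(k+1)/J}\longrightarrow0.$$
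This proves (12).

Apply $\mathcal J$ to the left side of (12) for each $i$. We obtain continuous maps of $\mathbf w$ that converge, uniformly on bounded sets, to a linear isomorphism $\mathcal E^n\to\mathbb R^{n(2k+4)}$. By Brouwer's theorem, they attain any prescribed value once $\rho$ is small. Prescribe the values $\pm1$ at $s=\pm1$, and zero derivatives of orders $1,\dots,k+1$ at both points. ∎

**Proof of the Theorem.** We may assume that $\varepsilon$ is smaller than $1$ and than the radius of $\mathcal U$. Choose an integer $k_*>\max(2\beta+6,\,2j)$. Start with $V^0=0$. Then $g_{V^0}\equiv\lambda_*$, so $0$ is a $k_*$-flat point.

At step $n\ge0$, apply Lemma 8 with $k=k_*+n$ to the $2^n$ flat points already constructed. Choose $\rho_n$ so small that $\rho_0<\varepsilon$, that $\rho_n<\rho_{n-1}/3$ for $n\geq1$, and that the new function $V^{n+1}$ satisfies
$$\|V^{n+1}-V^n\|_{C^{\lfloor(k_*+n)/2\rfloor}}<2^{-n-2}\varepsilon.$$
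Put $\delta_n=\rho_n^{k_*+n}$. For all signs $\omega_0,\dots,\omega_n\in\{\pm1\}$, the points $\sum_{i\le n}\omega_i\rho_i$ are distinct in $\mathbb T$ and are $(k_*+n+1)$-flat for $V^{n+1}$. Their critical values are $\lambda_*+\sum_{i\le n}\omega_i\delta_i$.

The functions $V^n$ converge in $C^\infty$ to some $V\in\mathcal U$ with $\|V\|_{C^j}<\varepsilon$, and $g_{V^n}\to g_V$ in $C^1$. Hence, for every $\omega\in\{\pm1\}^{\mathbb N_0}$,
$$g_V'\Big(\sum_i\omega_i\rho_i\Big)=0,\qquad g_V\Big(\sum_i\omega_i\rho_i\Big)=\lambda_*+\sum_i\omega_i\delta_i.$$
By Corollary 6, each of these values is an eigenvalue of $\Omega_V$, with an eigenfunction that has exactly two nodal domains. Since $\delta_{n+1}<\delta_n/3$, the values are pairwise distinct and form a Cantor set. ∎
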